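\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\d{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Wave maps driven by space-time white noise]{Rough solutions of the wave maps equation\\ driven by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wave map on $\R^{1+1}$ forced by space-time white noise is H\"older continuous only with exponents below $\frac12$, so the quadratic term of its equation has no classical meaning. We prove that, for every compact target and all data of locally finite energy, the classical solutions obtained by mollifying the noise at scale $\eps$ converge globally in time to a limit that is independent of the mollifier. One explicit finite counterterm is needed, and it vanishes for isotropic noise. Linear damping is allowed. The mollification error is $O(\eps^{\frac12-})$ in every moment. We also construct an explicit scheme with strong error $O(h^{\frac12-})$ on a mesh of size $h$. Neither exponent can be increased. The proof builds on an idea from low-regularity integrators: over a short step, the solution is compared with a free wave instead of being frozen.
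\end{abstract}

\maketitle

\section{The stochastic wave maps equation}

Let $M$ be a compact Riemannian manifold without boundary. This paper concerns maps $\phi:[0,\infty)\times\R\to M$ that solve
\begin{equation}\label{eq:swm}
\left\{
\begin{aligned}
&\nabla_t\partial_t\phi-\nabla_x\partial_x\phi+2\gamma\,\partial_t\phi=\sigma_0(\phi)+\sigma_k(\phi)\,\xi^k,\\
&\phi|_{t=0}=\phi_0,\qquad \partial_t\phi|_{t=0}=\phi_1 .
\end{aligned}
\right.
\end{equation}
Here $\nabla$ is the Levi-Civita connection, $\gamma\in\R$, and $\sigma_0,\dots,\sigma_{k_0}$ are smooth vector fields. The $\xi^k$ are independent space-time white noises, and repeated indices $k,l$ are summed from $1$ to $k_0$. The main example is \emph{isotropic noise}, where $M\subset\R^D$ and the $\sigma_k$ are the tangential projections of the coordinate vectors.

Equation \eqref{eq:swm} models a randomly kicked string confined to $M$. Its parabolic counterpart was solved locally in time by Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ}, as a limit of equations with mollified noise. The corresponding question for \eqref{eq:swm} is whether the mollified equations converge, and with which counterterms. The difficulty is that the equation contains products of $\partial_t\phi+\partial_x\phi$ with $\partial_t\phi-\partial_x\phi$, while even for a flat target $\phi$ is only of class $C^{\frac12-}$. The deterministic problem is locally well posed in $C^r\times C^{r-1}$ for $r>\frac12$, but for spheres its first Picard iterate is unbounded when $r\le\frac12$; see \cite{BLS}.

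Brze\'zniak and Ondrej\'at \cite{BO} constructed unique global solutions of the undamped equation when the noise is regular in space, with a spectral measure that has two finite moments. Brze\'zniak and Rana \cite{BR} obtained local solutions for a fractional Brownian sheet with Hurst indices above $\frac34$. White noise has indices $\frac12$. The regularity $C^{\frac12-}$ has been reached for the unforced equation with Brownian data: locally in time by Bringmann, L\"uhrmann and Staffilani \cite{BLS}, globally for Lie groups by Bringmann \cite{Bri}, and along subsequences of a lattice scheme for spheres by Brze\'zniak and Jendrej \cite{BJ}. In those works the random input consists of functions of one variable. On the numerical side, Marsden, Rousset and Schratz \cite{MRS} proved convergence of a splitting scheme for deterministic wave maps in three space dimensions at subcritical regularity.

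The closest earlier work comes from two-parameter stochastic calculus. Hajek \cite{Haj} treated scalar hyperbolic equations in Stratonovich form, and Florit and Nualart \cite{FN} proved a scalar diffusion approximation. Norris \cite{Nor} solved covariant hyperbolic equations on manifolds, driven by a Brownian sheet on a quadrant, by adjoining parallel translations and further auxiliary processes to the unknown. Our limit system \eqref{eq:Gamma} adapts this device to the Cauchy problem, and we claim no novelty for the device itself. To our knowledge, it has not been shown that wave maps with mollified forcing converge in the white noise limit for a curved target, even for a short time. Nor do we know of a convergent numerical method for \eqref{eq:swm}.

The purpose of this paper is to settle both questions. We start from the work of Cao, Li and Schratz \cite{CLS} on semilinear stochastic wave equations with rough data. They avoid H\"older continuity in time by expanding the noise coefficient around the free evolution, and they add up the resulting local errors by orthogonality. In one space dimension, free evolution across a small characteristic cell is given by d'Alembert's rule
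\begin{equation}\label{eq:flat}
f^\flat(t,x)=f(t-\tau,x-\tau)+f(t-\tau,x+\tau)-f(t-2\tau,x).
\end{equation}
We apply it with $\tau=2\eps$ to the noise coefficient $g$, written in a frame that is parallel along characteristics. Freezing $g$ at time $t-\tau$ costs $O(\tau^{1/2})$, whereas we show that
\begin{equation}\label{eq:gain}
g-g^\flat=O(\tau)\quad\text{in every moment.}
\end{equation}
The mollified noise $\xi_\eps$ has size $\eps^{-1}$, so this gain is exactly what is required. The product $g^\flat\xi_\eps$ is centered, and $(g-g^\flat)\xi_\eps$ is bounded and averages to the counterterm.

Curvature makes \eqref{eq:gain} harder to prove than its semilinear analogue, because parallel frames on neighbouring characteristics rotate against each other. We show that this rotation obeys a linear integral inequality whose random coefficients concentrate when averaged across characteristics. This gives bounds on every time interval, although the energy diverges as $\eps\to0$.

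Section \ref{sec:main} states the results. Section \ref{sec:prelim} contains the estimates that are uniform in $\eps$. In Section \ref{sec:proof} we derive the limit system and prove convergence. Section \ref{sec:impl} describes the implementation of the scheme and two examples.

\section{Notation and main results}\label{sec:main}

\subsection{Basic settings}

Write $\partial_\pm=\partial_t\pm\partial_x$. For $z=(t,x)$, the backward characteristics and the backward cone are
\[
z_s^\pm=(s,\,x\mp(t-s)),\quad 0\le s\le t,\qquad
\Delta(z)=\{(s,x'):s\ge0,\ |x'-x|\le t-s\}.
\]
For $w\in\Delta(z)$, let $\pi_z^\pm w$ be the point where the line $z^\pm$ meets the characteristic of the other family through $w$. We fix an arbitrary $T>0$ and work in $\cT=\Delta((T,0))$. Any two points of $\cT$ are joined in $\cT$ by two characteristic segments whose total length is comparable to their distance.

Let $W^k$ be the white noise measures on $[0,\infty)\times\R$. We denote by $\cF_t$, $\cG^+_v$ and $\cG^-_v$ the $\sigma$-fields that they generate on the sets $\{s\le t\}$, $\{s+x'\le v\}$ and $\{s-x'\le v\}$. The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, with $2\le q<\infty$.

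We embed $M$ isometrically in $\R^D$ and put $d=\dim M$. The second fundamental form $S$ is normalized so that parallel vector fields satisfy $\dot\zeta=S(\zeta,\dot\phi)$, and $\mathrm{Rm}$ is the curvature tensor. The data satisfy $\phi_1\in T_{\phi_0}M$ and
\begin{equation}\label{eq:energy}
\|\phi_0'\|_{L^2(-T,T)}+\|\phi_1\|_{L^2(-T,T)}\le\mathcal E .
\end{equation}
Constants in $\lesssim$ may depend on $M$, the vector fields, $\gamma$, $T$, $\mathcal E$, the mollifier and the exponents, but not on $\eps$ or $h$. A bound $\lesssim\eps^{\beta-}$ means $\lesssim\eps^{\beta-\delta}$ for every $\delta>0$.

Take $\rho\in C_c^\infty(\R^2)$ with integral one and support in $\{|t|+|x|\le1\}$. Put $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$, $\check\rho=\rho(-\,\cdot)$, and
\[
\xi^k_\eps(z)=\int\rho_\eps(z-w)\,W^k(\d w),\qquad
c_\rho=\frac12\int_{|x|\le t}\rho*\check\rho\;\d t\,\d x,\qquad
\sigma_*=\nabla_{\sigma_k}\sigma_k .
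\]
For smooth data and $0<\eps\le1$, let $\phi^\eps$ be the classical solution of
\begin{equation}\label{eq:reg}
\nabla_t\partial_t\phi-\nabla_x\partial_x\phi+2\gamma\,\partial_t\phi
=\sigma_0(\phi)-c_\rho\,\sigma_*(\phi)+\sigma_k(\phi)\,\xi^k_\eps .
\end{equation}

We rewrite \eqref{eq:reg} as a first-order system, omitting the index $\eps$ on the unknowns. Let $E_0(x)\in\R^{D\times d}$ be an orthonormal tangent frame that is parallel along $\phi_0$. Define frames $E^\pm$ by $\nabla_\pm E^\pm=0$ and $E^\pm|_{t=0}=E_0$, and set
\[
P^\pm=e^{-\gamma t}E^\pm,\quad Q^\pm=e^{\gamma t}(E^\pm)^\top,\quad
a^\pm=Q^\pm\partial_\mp\phi,\quad g_j^\pm=Q^\pm\sigma_j(\phi),\quad j\in\{*,0,\dots,k_0\}.
\]
We also introduce $J^\pm$ and $K^\pm$, which vanish at $t=0$, through the second line of
\begin{equation}\label{eq:system}
\begin{aligned}
\partial_\pm\phi&=P^\mp a^\mp,&
\partial_\pm E^\pm&=S(E^\pm,P^\mp a^\mp),\\
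\partial_\pm J^\pm&=g_0^\pm-\gamma\,Q^\pm P^\mp a^\mp,\qquad&
\partial_\pm K^\pm&=(E^\pm)^\top\mathrm{Rm}(P^\mp a^\mp,P^\pm\,\cdot\,)E^\pm .
\end{aligned}
\end{equation}
Thus $K^\pm$ is a linear map from $\R^d$ to $\R^{d\times d}$. The left-hand side of \eqref{eq:reg} equals $\nabla_\pm\partial_\mp\phi+\gamma\partial_+\phi+\gamma\partial_-\phi$, so the equation becomes
\begin{equation}\label{eq:a}
\partial_\pm a^\pm=g_k^\pm\xi_\eps^k-c_\rho g_*^\pm+\partial_\pm J^\pm .
\end{equation}
The right-hand side grows linearly in $a^\mp$. Hence the first derivatives of $\phi^\eps$ stay bounded on compact sets, and $\phi^\eps$ is global.

The transversal rotation of the frames is $\omega^\pm=(E^\pm)^\top\nabla_\mp E^\pm$. It vanishes at $t=0$ because $E_0$ is parallel. Commuting $\nabla_+$ with $\nabla_-$ and then integrating by parts gives
\begin{equation}\label{eq:omega}
\partial_\pm\omega^\pm=(\partial_\pm K^\pm)a^\pm,\qquad
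\omega^\pm=K^\pm a^\pm-\hat a^\pm,\qquad
\hat a^\pm(z)=\int_0^t(K^\pm\partial_\pm a^\pm)(z_s^\pm)\,\d s .
\end{equation}

We group the unknowns as
\[
p^\pm=(t,\phi,E^\pm),\qquad \kappa^\pm=(J^\pm,K^\pm),\qquad y^\pm=(p^\pm,\kappa^\pm),
\]
and write $p=(p^+,p^-)$, and similarly $\kappa$ and $y$. Then \eqref{eq:system}, together with the identity $\partial_\pm E^\mp=S(E^\mp,P^\mp a^\mp)+E^\mp\omega^\mp$, takes the form
\begin{equation}\label{eq:abstract}
\partial_\pm y^\pm=F_0^\pm(p)+F^\pm(p)a^\mp,\qquad
\partial_\pm p=V_0+V^\pm(p)[a^\mp,\omega^\mp].
\end{equation}
Here $V_0$ is the constant vector that records $\partial_\pm t=1$, and $V^\pm(p)$ is linear in the pair $(a,\omega)$. The variable $p$ ranges over a compact set. We extend all coefficients to smooth compactly supported functions of $p$ on the ambient Euclidean space.

\subsection{The limit system, the scheme and their convergence}

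Call a jointly measurable random field $y$ on $\cT$ \emph{admissible} if $y(z)$ depends only on the noise in $\Delta(z)$ and $\sup_z\|y(z)\|_q<\infty$ for all $q$. No constraint is imposed on $y$. In particular, $y^+$ and $y^-$ carry separate copies of $\phi$. Put
\[
y_0=(0,\phi_0,E_0,0,0),\qquad a_0^\pm(t,x)=\big(E_0^\top(\phi_1\mp\phi_0')\big)(x\mp t).
\]
With $\dot F^\pm(p)[a,\omega]=DF^\pm(p)\,V^\pm(p)[a,\omega]$, define for two states $y,y'$
\begin{equation}\label{eq:b}
b^\pm(y,y')=\frac18\,\dot F^\pm(p)\big[g_k^\mp(p'),\,(K^\mp-K'^{\mp})g_k^\mp(p')\big]\,g_k^\mp(p').
\end{equation}
The limit system is $y=\Gamma y$, where
\begin{equation}\label{eq:Gamma}
\begin{aligned}
(\Gamma y)^\pm(z)={}&y_0(x\mp t)+\int_0^t\big[F_0^\pm(p)+F^\pm(p)(a_0^\mp+J^\mp)\big](z_s^\pm)\,\d s\\
&+\frac12\int_{\Delta(z)}F^\pm\big(p(\pi_z^\pm w)\big)\,g_k^\mp\big(p(w)\big)\,W^k(\d w)
+\int_{\Delta(z)}b^\pm\big(y(\pi_z^\pm w),y(w)\big)\,\d w .
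\end{aligned}
\end{equation}
The stochastic integral is an It\^o integral for the filtration $(\cG_v^\pm)$; see \cite{CW}. The map $\Gamma$ does not involve $\rho$.

\begin{theorem}\label{thm:main}
Let $T>0$, $q\ge2$ and $0\le\alpha<\frac12$, and assume \eqref{eq:energy}.
\begin{enumerate}
\item[(i)] The system $y=\Gamma y$ has an admissible solution, which is unique up to modification. Its two copies of $\phi$ coincide, take values in $M$, and have a version in $C^\alpha(\cT)$. The field $\phi$ does not depend on the embedding, the frame $E_0$, the extensions or $T$. It is therefore defined on all of $[0,\infty)\times\R$.
\item[(ii)] If the data are smooth and satisfy $|\phi_0'|+|\phi_1|\le\mathcal E\eps^{-1/2}$ on $[-T,T]$, then the solution of \eqref{eq:reg} satisfies
\[
\Big(\E\|\phi^\eps-\phi\|_{C^\alpha(\cT)}^q\Big)^{1/q}\lesssim\eps^{\frac12-\alpha-}.
\]
\item[(iii)] Let $\bar\phi$ correspond to other data satisfying \eqref{eq:energy}, at distance $\mathsf d$ from $(\phi_0,\phi_1)$ in $W^{1,1}(-T,T)\times L^1(-T,T)$. Then
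\[
\Big(\E\|\bar\phi-\phi\|_{C^\alpha(\cT)}^q\Big)^{1/q}\lesssim\mathsf d^{\,1-2\alpha-}.
\]
\end{enumerate}
\end{theorem}

Any data of locally finite energy can be approximated in $H^1\times L^2$ by smooth data with $|\phi_0'|+|\phi_1|\lesssim\eps^{-1/2}$. By (ii) and (iii), the classical solutions converge to $\phi$ along every such approximation. For isotropic noise $\sigma_*=0$ (Example \ref{ex:iso}), so no counterterm is needed at all.

To compute $\phi$, let $h=T/N$ with $N$ an integer. Introduce the nodes $z_{ij}=\big(\frac{i+j}2h,\frac{j-i}2h\big)$ and the cells
\[
C_{ij}=\{ih\le t-x<(i+1)h,\ \ jh\le t+x<(j+1)h,\ \ t\ge0\}.
\]
The numerical solution $y^h$ equals $Y_{ij}$ on $C_{ij}$, where
\begin{equation}\label{eq:scheme}
Y_{ij}^\pm=y_0\big(\tfrac{j-i}2h\big)\quad\text{for } i+j\in\{-1,0\},\qquad
Y_{ij}=(\Gamma y^h)(z_{ij})\quad\text{for } i+j\ge1 .
\end{equation}
Section \ref{sec:impl} shows that this is an explicit recursion with cost $O(h^{-2})$. Let $\phi^h$ be a measurably chosen nearest point of $M$ to the $\phi$-component of $(y^h)^+$.

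\begin{theorem}\label{thm:scheme}
Under \eqref{eq:energy}, for every $q\ge2$,
\[
\sup_{z\in\cT}\Big(\E|\phi^h(z)-\phi(z)|^q\Big)^{1/q}\lesssim h^{\frac12-}.
\]
\end{theorem}

\section{Preliminary estimates}\label{sec:prelim}

In this section and in Section \ref{sec:constr}, the data are as in Theorem \ref{thm:main}(ii), the unknowns belong to $\phi^\eps$, $\xi=\xi_\eps$ and $\tau=2\eps$. Each statement has a mirror image under $x\mapsto-x$, with the signs exchanged, which we use without comment.

We write $X=O(\delta)$ if $\|X\|_q\lesssim\delta$ for every $q$, uniformly in the points of $\cT$ involved. Since $\xi=O(\eps^{-1})$, Gronwall's inequality and \eqref{eq:system}--\eqref{eq:omega} give the crude bounds $a,\kappa=O(\eps^{-1})$ and $\omega,\hat a=O(\eps^{-2})$.

For fixed $z=(t,x)$ put
\[
v_s=x-t+2s,\qquad w_{s,r}=(r,v_s-r),\qquad \cH_s=\cG^+_{v_s+\eps}.
\]
The points $w_{s,r}$ with $0\le r\le s\le t$ parametrize $\Delta(z)$. We have $\d w=2\,\d r\,\d s$ and $\pi_z^+w_{s,r}=z_s^+$. We abbreviate $f(z_s^+)$ to $f(s)$, and $\|f\|_{L^\nu}$ is the norm in $s\in(0,t)$. By finite speed of propagation, the unknowns at $(t,x)$ depend only on the noise in $\Delta((t+\eps,x))$. Together with the support condition on $\rho$, this gives:
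\begin{equation}\label{eq:indep}
\begin{gathered}
\text{the unknowns and $\xi$ at $w_{s,r}$ are measurable for both $\cH_s$ and $\cF_{r+\eps}$;}\\
\text{$\xi(w_{s,r})$ is independent of $\cH_{s-\eps}\vee\cF_{r-\eps}$.}
\end{gathered}
\end{equation}

The first lemma sums centered local errors.

\begin{lemma}\label{lem:sum}
Let $\eta$ be adapted to a filtration $(\mathcal A_s)_{s\in\R}$, with $\E[\eta(s)\,|\,\mathcal A_{s-\ell}]=0$ for some $\ell>0$. Then, for every interval $I$,
\[
\Big\|\int_I\eta\,\d s\Big\|_q\lesssim\Big(\ell\int_I\|\eta(s)\|_q^2\,\d s\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Extend $\eta$ by zero outside $I$ and write the integral as $\int_0^\ell\sum_j\eta(s+j\ell)\,\d s$. For each $s$ the summands are martingale differences. By the Burkholder and Minkowski inequalities, their sum has norm $\lesssim(\sum_j\|\eta(s+j\ell)\|_q^2)^{1/2}$. Now apply the Cauchy--Schwarz inequality in $s$.
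\end{proof}

Define $f^\flat$ by \eqref{eq:flat} for $t\ge2\tau$, and by $f^\flat(t,x)=f(0,x)$ for $t<2\tau$. If $f$ is a function of the unknowns, then $f^\flat(t,x)$ is $\cF_{t-\eps}$-measurable. Let $\Diamond(z)$ be the characteristic square with top vertex $z$ and bottom vertex $(t-2\tau,x)$.

\begin{lemma}[Deviation from the free wave]\label{lem:free}
For smooth $f$ and $t\ge2\tau$,
\begin{equation}\label{eq:dal}
f(z)-f^\flat(z)=\frac12\int_{\Diamond(z)}\partial_-\partial_+f\,\d w .
\end{equation}
Moreover, $|\partial_+g_k^+|\lesssim1+|a^-|$, and there are bilinear maps $B_k(p)$, smooth in $p$, such that
\begin{equation}\label{eq:mixed}
\partial_-\partial_+g_k^+=(Q^+\nabla_{\sigma_l}\sigma_k)\,\xi^l+B_k(p)\big[(1,a^+,\omega^+),(1,a^-)\big].
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq:dal} is d'Alembert's formula. Since $\nabla_+E^+=0$, we have
\[
\partial_+g_k^+=\gamma g_k^++Q^+\nabla_{P^-a^-}\sigma_k .
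\]
Apply $\partial_-$, using \eqref{eq:abstract} for the coefficients and \eqref{eq:a} for $a^-$. The noise appears only through $\partial_-a^-$, and $P^-g_l^-=\sigma_l$.
\end{proof}

Integrating \eqref{eq:a} gives the decomposition
\begin{equation}\label{eq:decomp}
a^\pm=a_0^\pm+J^\pm+m^\pm+R^\pm,
\end{equation}
where
\[
m^\pm(z)=\int_0^t\big[(g_k^\pm)^\flat\xi^k\big](z_s^\pm)\,\d s,\qquad
R^\pm(z)=\int_0^t\big[\big(g_k^\pm-(g_k^\pm)^\flat\big)\xi^k-c_\rho g_*^\pm\big](z_s^\pm)\,\d s .
\]
By the assumptions on the data, $|a_0^-|\lesssim\eps^{-1/2}$ and $\|a_0^-\|_{L^2}\lesssim1$.

To close a Gronwall argument in a fixed moment, we need random coefficients that behave like constants. Call $X\ge0$ \emph{tame} if there is a constant $C$ such that $(X-C)_+=O(\eps^n)$ for every $n$. Sums, products, positive powers and averages of uniformly tame variables are tame. Any $X\le C+O(\eps^{1/2})$ is tame, because $(|Y|-1)_+\le|Y|^n$. If $X$ is tame and $Y=O(\eps^{-n})$ for some $n$, then H\"older's inequality gives
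\begin{equation}\label{eq:tame}
\|XY\|_q\lesssim1+\|Y\|_q .
\end{equation}

\begin{lemma}\label{lem:m}
We have $\E[m^-(s)\,|\,\cH_{s-\eps}]=0$ and $m^-=O(\eps^{-1/2})$. The variables $\eps\|\xi\|_{L^6}$ and $\eps^{1/2}\|m^-\|_{L^6}$ are tame.
\end{lemma}

\begin{proof}
Write $m^-(s)=\int_0^s\eta(r)\,\d r$ with $\eta(r)=[(g_k^-)^\flat\xi^k](w_{s,r})$. By \eqref{eq:indep},
\begin{equation}\label{eq:centered}
\E\big[\eta(r)\,\big|\,\cH_{s-\eps}\vee\cF_{r-\eps}\big]=0 .
\end{equation}
For $A\in\cH_{s-\eps}$, boundedness of $g^\flat$ and independence give $\|1_A\eta(r)\|_q\lesssim\eps^{-1}\mathbb P(A)^{1/q}$. Lemma \ref{lem:sum} with $\mathcal A_r=\cH_{s-\eps}\vee\cF_{r+\eps}$ then yields
\[
\E\big[|m^-(s)|^q\,\big|\,\cH_{s-\eps}\big]\lesssim\eps^{-q/2}.
\]
Subtract from $\eps^3|m^-(s)|^6$ its conditional mean, which is bounded, and apply Lemma \ref{lem:sum} with $\mathcal A_s=\cH_s$. This gives $\eps^3\|m^-\|_{L^6}^6\le C+O(\eps^{1/2})$. The same argument applies to $|\eps\xi(s)|^6$.
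\end{proof}

We shall use the following consequence of H\"older's inequality:
\begin{equation}\label{eq:conv}
\int_0^t\big|\Psi(s)-\Psi((s-\ell)_+)\big|\,|\eta(s)|\,\d s\lesssim\ell\,\|\Psi'\|_{L^{3/2}}\|\eta\|_{L^6}.
\end{equation}

\begin{lemma}\label{lem:a}
Let $U^-(z)=\eps^{1/2}\|a^-\|_{L^6}$, and let $U^+(z)$ be its mirror image. Then $U^\pm$ are tame and $a^\pm=O(\eps^{-1/2})$.
\end{lemma}

\begin{proof}
For $s\ge2\tau$, the quantity $(g_k^+-(g_k^+)^\flat)(s)$ is the difference of two increments of $g_k^+$ in the direction $\partial_+$. One lies on the line through $z$ and the other on the line through $z'=z^-_{t-\tau}$. We bound both by Lemma \ref{lem:free} and \eqref{eq:conv}. The range $s<2\tau$ contributes at most $C\eps^{1/2}\|\xi\|_{L^6}$ to $R^+$. Also $|J^+|\lesssim1+\|a^-\|_{L^6}$. Hence \eqref{eq:decomp} gives
\begin{equation}\label{eq:a-point}
\eps^{1/2}|a^+(z)|\le\eps^{1/2}|m^+(z)|+X(z)\big(1+U^-(z)+U^-(z')\big)
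\end{equation}
with $X$ tame. The term with $z'$ is absent when $t<2\tau$.

Integrate the sixth power of \eqref{eq:a-point} along $z^-$. By Lemma \ref{lem:m} and the crude bounds,
\[
U^+(z)^6\le C_1+Z(z)+C_1\int_0^t\big(U^-(z_s^-)^6+U^-((z_s^-)')^6\big)\,\d s ,
\]
where $C_1$ is a constant and $0\le Z=O(\eps^n)$ for every $n$. The variables $\big((U^\pm)^6-C_1e^{2C_1t}\big)_+$ satisfy this inequality and its mirror image with the additive constant removed. By Gronwall's inequality in $L^q(\Omega)$, they are $O(\eps^n)$ for every $n$. Thus $U^\pm$ are tame, and \eqref{eq:a-point} gives the bound on $a^\pm$.
\end{proof}

The next lemma controls the curvature terms on the whole time interval.

\begin{lemma}[Uniform bounds]\label{lem:uniform}
We have
\begin{equation}\label{eq:bounds}
\kappa^\pm,R^\pm=O(1),\qquad
\hat a^\pm,\omega^\pm,\partial_\pm p,\partial_\pm\kappa^\pm=O(\eps^{-1/2}),\qquad
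\partial_\pm a^\pm,\partial_\pm\omega^\pm=O(\eps^{-1}).
\end{equation}
Moreover, $g_k^\pm-(g_k^\pm)^\flat$ is $O(\eps)$ for $t\ge2\tau$ and $O(\eps^{1/2})$ for $t<2\tau$.
\end{lemma}

\begin{proof}
Fix $q$. Let $\Lambda(t)=1+\sup\|\kappa(w)\|_q$, where $w$ runs over the points of $\cT$ up to time $t$. This is finite by the crude bounds. Below, $X$ denotes various tame variables.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:ahat}
\eps^{1/2}\|\hat a^\pm(z)\|_q\lesssim\Lambda(t).
\end{equation}
Put $\Psi_k=K^+g_k^+$, so that $|\Psi_k'|\lesssim(1+|K^+|)(1+|a^-|)$. By \eqref{eq:a}, \eqref{eq:conv} and Lemmas \ref{lem:m} and \ref{lem:a},
\[
\Big|\hat a^+(z)-\int_0^t\Psi_k((s-\tau)_+)\,\xi^k(s)\,\d s\Big|\le\eps^{-1/2}X\,\big\|1+|K^+|\big\|_{L^2}.
\]
In the integral, $\Psi_k((s-\tau)_+)$ is $\cF_{s-\eps}$-measurable and $\xi^k(s)$ is independent of $\cF_{s-\eps}$. Lemma \ref{lem:sum} therefore bounds its norm by $C\eps^{-1/2}\Lambda(t)$. With \eqref{eq:tame}, this proves \eqref{eq:ahat}.

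Now set $\Theta=1+|K^-|+\eps^{1/2}|\hat a^-|$. Then
\begin{equation}\label{eq:Theta}
\|\Theta(z)\|_q\lesssim\Lambda(t),\qquad 1+|a^-|+|\omega^-|\le(\eps^{-1/2}+|a^-|)\,\Theta .
\end{equation}

\emph{Step 2.} Let $G_0$ and $G$ be the $\kappa$-components of $F_0^+(p)$ and $F^+(p)$. Then
\[
\kappa^+(z)=\int_0^t\big[G_0+G(a_0^-+J^-)\big]\,\d s+\int_0^tGR^-\,\d s+\int_0^tGm^-\,\d s .
\]
The first integral has norm $\lesssim1+\int_0^t\Lambda$.

The second is at most $C+C\int_{\Delta(z)}|g^--(g^-)^\flat|\,|\xi|\,\d w$. Times below $2\tau$ contribute $O(1)$. For the other times we use \eqref{eq:dal}, the mirror image of \eqref{eq:mixed}, \eqref{eq:Theta} and H\"older's inequality. With all norms taken over $\Delta(z)$, their contribution is at most
\[
C\eps^2\|\xi\|_{L^6}\Big(\|\xi\|_{L^6}+\big\|1+|a^+|\big\|_{L^6}\big\|\eps^{-1/2}+|a^-|\big\|_{L^6}\|\Theta\|_{L^2}\Big)
\le X\big(1+\|\Theta\|_{L^2(\Delta(z))}\big).
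\]
Here we averaged the tame line integrals of Lemmas \ref{lem:m} and \ref{lem:a}.

In the third integral, $\int_0^tG((s-\eps)_+)m^-(s)\,\d s=O(1)$ by Lemmas \ref{lem:sum} and \ref{lem:m}. By \eqref{eq:abstract}, \eqref{eq:conv} and \eqref{eq:Theta}, the remaining part is at most
\[
C\eps\,\|m^-\|_{L^6}\big\|\eps^{-1/2}+|a^-|\big\|_{L^6}\|\Theta\|_{L^2}\le X\|\Theta\|_{L^2}.
\]

Take $L^q(\Omega)$ norms and use \eqref{eq:tame} and Minkowski's inequality. Together with the mirror estimate, this gives
\[
\Lambda(t)\lesssim1+\Big(\int_0^t\Lambda(s)^2\,\d s\Big)^{1/2}.
\]
Hence $\Lambda(T)\lesssim1$, and $\kappa=O(1)$ because $q$ was arbitrary.

The second and third groups of bounds in \eqref{eq:bounds} now follow from \eqref{eq:ahat} and \eqref{eq:a}--\eqref{eq:abstract}. Lemma \ref{lem:free} gives $g-g^\flat=O(\eps)$ for $t\ge2\tau$, and the bound on $\partial_\pm p$ covers $t<2\tau$. These two estimates imply $R^\pm=O(1)$.
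\end{proof}

\begin{lemma}[Short increments]\label{lem:incr}
If $|z-z'|\lesssim\eps$, then $y(z)-y(z')=O(\eps^{1/2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:bounds} and symmetry, it remains to treat $\kappa^+$ when $z'=z^-_{t-\ell}$ with $\ell\lesssim\eps$. Write $\delta f(s)=f(w_{s,s})-f(w_{s,s-\ell})$, which is an increment in the direction $\partial_-$. Then
\[
\kappa^+(z)-\kappa^+(z')=\kappa^+(z_\ell^+)+\int_\ell^t\delta\big[G_0+Ga^-\big](s)\,\d s .
\]
We have $\delta a_0^-=0$. By Lemma \ref{lem:uniform}, the quantities $\kappa^+(z_\ell^+)$, $\delta p$, $\delta J^-$ and $\delta R^-$ are $O(\eps^{1/2})$, while $\delta m^-$, $\delta a^-$ and $\delta\omega^-$ are $O(1)$. Thus, up to $O(\eps^{1/2})$, the right-hand side equals
\[
\int_\ell^t\big[\delta G(s)\,m^-(s)+G(w_{s,s-\ell})\,\delta m^-(s)\big]\,\d s .
\]
The integrand is $O(1)$, so we may assume $s\ge\ell+\eps$. By \eqref{eq:abstract} and the bounds just listed, $\frac{\d}{\d s}\delta G=\delta[\partial_+G]=O(1)$. Evaluating the two coefficients at $s-\eps$ instead of $s$ therefore changes the integrand by $O(\eps^{1/2})$. The new integrand is centered given $\cH_{s-\eps}$, by \eqref{eq:centered}. Lemma \ref{lem:sum} completes the proof.
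\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first show that the mollified solution satisfies the limit system up to a remainder $O(\eps^{1/2})$. A single stability estimate then gives both theorems.

\subsection{Construction of the limit system (\ref{eq:Gamma})}\label{sec:constr}

The counterterm is determined by the following lemma. Put $\hat m^\pm(z)=\int_0^t[(K^\pm g_k^\pm)^\flat\xi^k](z_s^\pm)\,\d s$.

\begin{lemma}\label{lem:R}
We have $R^\pm=O(\eps^{1/2})$ and $\hat a^\pm=\hat m^\pm+O(1)$.
\end{lemma}

\begin{proof}
In $R^+(z)$, the range $s\le3\tau$ contributes $O(\eps^{1/2})$ by Lemma \ref{lem:uniform}. For $s>3\tau$, insert \eqref{eq:dal} and \eqref{eq:mixed}, and make two replacements. First, replace $p$ by $p(z^+_{s-3\tau})$ everywhere, including in $g_*^+$. Second, for $w\in\Diamond(z_s^+)$, replace $(a^+,\omega^+)(w)$ and $a^-(w)$ by their values at $w^+_{s-3\tau}$ and $w^-_{s-3\tau}$, respectively. In other words, we let these quantities evolve freely from time $s-3\tau$.

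By \eqref{eq:bounds}, this changes $p$ by $O(\eps^{1/2})$, and $a^\pm,\omega^+$ by $O(1)$. So \eqref{eq:mixed} changes by $O(\eps^{-1/2})$, and the integrand of $R^+$ changes by $O(\eps^{1/2})$.

The replaced quantities are $\cF_{s-2\tau-\eps}$-measurable, and $\xi$ on $\Diamond(z_s^+)$ is independent of this $\sigma$-field. The term containing $B_k$ is linear in $\xi$, hence conditionally centered. For the other term,
\[
\E\Big[\xi^k(s)\cdot\frac12\int_{\Diamond(z_s^+)}\xi^l\,\d w\Big]
=\frac{\delta_{kl}}2\int_{\Diamond(z_s^+)}(\rho_\eps*\check\rho_\eps)(z_s^+-w)\,\d w=\delta_{kl}\,c_\rho .
\]
Its conditional mean thus cancels $-c_\rho g_*^+$. The new integrand is $O(1)$ and centered, so Lemma \ref{lem:sum} with $\mathcal A_s=\cF_{s+\eps}$ gives $R^+=O(\eps^{1/2})$.

For the second claim, let $\Psi_k=K^+g_k^+$ and $\Psi=\gamma K^+Q^+P^-$. By \eqref{eq:a},
\[
\hat a^+(z)-\hat m^+(z)=\int_0^t(\Psi_k-\Psi_k^\flat)\xi^k\,\d s-\int_0^t\Psi a^-\,\d s+O(1).
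\]
The derivative $\partial_+\Psi_k$ is affine in $a^-$, with coefficients that are smooth in $p$ and affine in $K^+$. By Lemmas \ref{lem:uniform} and \ref{lem:incr}, it changes by $O(1)$ over a step $\tau$ in the direction $\partial_-$. Hence $\Psi_k-\Psi_k^\flat=O(\eps)$ for $s\ge2\tau$, and the first integral is $O(1)$.

In the second integral, replace $a^-$ by $m^-$ and then $\Psi(s)$ by $\Psi((s-\eps)_+)$. Each change costs $O(1)$, and what remains is $O(1)$ by Lemma \ref{lem:sum}.
\end{proof}

The shifted field $\tilde y(t,x)=y((t-\eps)_+,x)$ is admissible, and $\tilde y=y+O(\eps^{1/2})$. Fix $z$ and write $\mathbf g_k=(g_k^-,K^-g_k^-)$ and $\mathbf m=(m^-,\hat m^-)$. The process
\[
\mathbf A(s)=\frac12\int_{\Delta(z_s^+)}\mathbf g_k(\tilde y(w))\,W^k(\d w),\qquad 0\le s\le t,
\]
is a continuous $(\cG^+_{v_s})$-martingale. Its integrand is adapted to backward cones. Approximation by step functions on characteristic cells therefore shows that it is also an It\^o integral for $(\cF_t)$.

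The kernel $\chi(\theta)=2\int\rho(r,2\theta-r)\,\d r$ has integral one and support in $[-\frac12,\frac12]$. With $\chi_\eps=\eps^{-1}\chi(\cdot/\eps)$, set
\[
\mathbf n(s)=\int\chi_\eps(s-\theta)\,\d\mathbf A(\theta),\qquad \eps\le s\le t-\eps .
\]
Then $\mathbf n(s)$ is $O(\eps^{-1/2})$, is $\cH_s$-measurable, and is centered given $\cH_{s-\eps}$. We denote the first components of $\mathbf A$ and $\mathbf n$ by $A$ and $n$.

\begin{lemma}\label{lem:n}
For $\eps\le s\le t-\eps$ we have $\mathbf m(s)=\mathbf n(s)+O(1)$.
\end{lemma}

\begin{proof}
By the stochastic Fubini theorem, both are It\^o integrals for $(\cF_t)$. Their integrands at $w=w_{\theta,r'}$ are
\[
\int_0^s\mathbf g_k^\flat(w_{s,r})\,\rho_\eps(w_{s,r}-w)\,\d r
\qquad\text{and}\qquad
\frac12\chi_\eps(s-\theta)\,\mathbf g_k(\tilde y(w))\,1_{\Delta(z)}(w).
\]
Both are $O(\eps^{-1})$ and vanish unless $|s-\theta|\le\eps/2$ and $r'\le s+\eps$. We have $\int_\R\rho_\eps(w_{s,r}-w)\,\d r=\frac12\chi_\eps(s-\theta)$. By Lemma \ref{lem:incr}, the integrands thus differ by $O(\eps^{-1/2})$ on the part of this strip where $\eps\le r'\le s-\eps$. That part has area $O(\eps)$, and the rest has area $O(\eps^2)$. The Burkholder--Davis--Gundy (BDG) inequality gives the claim.
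\end{proof}

\begin{lemma}[Consistency]\label{lem:cons}
We have $\tilde y-\Gamma\tilde y=O(\eps^{1/2})$.
\end{lemma}

\begin{proof}
Write $F=F^+(p)$ and $I=[2\eps,t-\eps]$, which may be empty. By \eqref{eq:abstract}, \eqref{eq:decomp} and Lemma \ref{lem:R},
\[
y^+(z)=y_0(x-t)+\int_0^t\big[F_0^+(p)+F(a_0^-+J^-)\big]\,\d s+I_1+I_2+O(\eps^{1/2}),
\]
where
\[
I_1=\int_IF(s-\eps)\,m^-(s)\,\d s,\qquad I_2=\int_I\big(F(s)-F(s-\eps)\big)\,m^-(s)\,\d s .
\]
In the first integral we may replace $y$ by $\tilde y$ at cost $O(\eps^{1/2})$.

\emph{The term $I_1$.} The difference $m^--n$ is $O(1)$ and centered given $\cH_{s-\eps}$. Lemma \ref{lem:sum} and the stochastic Fubini theorem give
\[
I_1=\int_0^t\Big(\int_IF(s-\eps)\chi_\eps(s-\theta)\,\d s\Big)\d A(\theta)+O(\eps^{1/2}).
\]
The inner integral is bounded and $\cG^+_{v_\theta}$-measurable. It equals $F^+(\tilde p(z_\theta^+))+O(\eps^{1/2})$ outside a set of $\theta$ of length $O(\eps)$. By the BDG inequality,
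\[
I_1=\int_0^tF^+(\tilde p(z_\theta^+))\,\d A(\theta)+O(\eps^{1/2}),
\]
and this is the stochastic integral in $(\Gamma\tilde y)^+(z)$.

\emph{The term $I_2$.} Define the bilinear map
\[
\mathcal D(s)\big[(a,\hat a)\otimes a'\big]=\dot F^+(p(s))\big[a,\,K^-(s)a-\hat a\big]\,a' .
\]
By \eqref{eq:omega} and \eqref{eq:abstract}, $F'=\dot F^+(p)[a^-,K^-a^--\hat a^-]+O(1)$. By Lemmas \ref{lem:R} and \ref{lem:n}, $(a^-,\hat a^-)=\mathbf n+(a_0^-,0)+O(1)$. The contribution of $a_0^-$ to $I_2$ is $O(\eps^{1/2}\|a_0^-\|_{L^1})$. Using also Lemma \ref{lem:incr}, we obtain
\[
I_2=\int_I\mathcal D(s-2\eps)[\Xi(s)]\,\d s+O(\eps^{1/2}),\qquad
\Xi(s)=\Big(\int_{s-\eps}^s\mathbf n(s')\,\d s'\Big)\otimes n(s)=O(1).
\]
Both factors of $\Xi(s)$ are integrals of deterministic functions against $\mathbf A$ over $[s-\frac32\eps,s+\frac12\eps]$. Let $\bar\chi_\eps(\theta)=\int_{-\infty}^\theta\chi_\eps$. The joint bracket of the two factors is
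\[
\int(\bar\chi_\eps\chi_\eps)(s-\theta)\,\mathcal C(\theta)\,\d\theta,\qquad
\mathcal C(\theta)=\frac12\int_0^\theta(\mathbf g_k\otimes g_k^-)(\tilde y(w_{\theta,r}))\,\d r .
\]
Since $\int\bar\chi_\eps\chi_\eps=\frac12$, Lemma \ref{lem:incr} shows that the bracket equals $\frac12\mathcal C(s)+O(\eps^{1/2})$. The difference between $\Xi(s)$ and the bracket is $\cH_s$-measurable and centered given $\cH_{s-2\eps}$. By Lemma \ref{lem:sum},
\[
I_2=\frac12\int_0^t\mathcal D(s)[\mathcal C(s)]\,\d s+O(\eps^{1/2}).
\]
Replace $y$ by $\tilde y$ in $\mathcal D$ and use $\d w=2\,\d r\,\d s$. The result is the last term of \eqref{eq:Gamma}, with $b^+$ given by \eqref{eq:b}.
\end{proof}

\subsection{Error estimates in Theorem \ref{thm:main}}

The drift in \eqref{eq:Gamma} is not globally Lipschitz. However, it is affine in $\kappa$, so Gaussian tails for just one of the two fields suffice.

\begin{lemma}[Stability]\label{lem:stab}
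Let $y$ and $\bar y$ be admissible. Suppose that the $\kappa$-component of $y$ satisfies
\begin{equation}\label{eq:subg}
\sup_z\|\kappa(z)\|_\nu\le C_0\sqrt\nu\qquad\text{for all }\nu\ge2 .
\end{equation}
If $\|y-\Gamma y\|_q+\|\bar y-\Gamma\bar y\|_q\le\eta$ on $\cT$ and $\eta\lesssim1$, then $\sup_z\|y(z)-\bar y(z)\|_q\lesssim\eta^{1-}$.
\end{lemma}

\begin{proof}
For bounded Lipschitz $f$ and $\lambda\ge1$,
\[
|f(p)\kappa-f(\bar p)\bar\kappa|\lesssim\lambda|p-\bar p|+|\kappa-\bar\kappa|+|\kappa|1_{|\kappa|>\lambda}.
\]
By \eqref{eq:subg}, the last term has norm $\lesssim e^{-c\lambda^2}$. Let $\mathsf e(t)$ be the supremum of $\|y-\bar y\|_q$ up to time $t$. We apply the BDG inequality to the stochastic integral and the Cauchy--Schwarz inequality to the term with $a_0^\mp$. This gives
\[
\mathsf e(t)\le\eta+Ce^{-c\lambda^2}+C\Big(\int_0^t\mathsf e^2\,\d s\Big)^{1/2}+C\lambda\int_0^t\mathsf e\,\d s .
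\]
Multiply by $e^{-\mu t}$ and take the supremum over $t$. If $\mu=C'\lambda$ with $C'$ large, then $C(2\mu)^{-1/2}+C\lambda/\mu\le\frac12$, and both integrals are absorbed. Hence
\[
\mathsf e(T)\lesssim e^{C'\lambda T}\big(\eta+e^{-c\lambda^2}\big).
\]
Choose $\lambda=1+(|\log\eta|/c)^{1/2}$, or let $\lambda\to\infty$ if $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence and uniqueness.} Define $\Gamma_j$ by projecting each occurrence of $\kappa$ on the right of \eqref{eq:Gamma} onto the ball of radius $j$. The coefficients are then globally Lipschitz. By the estimates of the last proof, $\Gamma_j$ is a contraction on $L^q(\Omega)$-continuous admissible fields for the norm $\sup_ze^{-\mu t}\|\cdot\|_q$, with $\mu=\mu(j,q)$ large. Its Picard iterates converge for every $q$ to an admissible fixed point $y_j$.

The stochastic integrand is bounded, the BDG constant is $O(\sqrt\nu)$, and the drift is bounded by $C(1+|\kappa|)$. Gronwall's inequality therefore gives \eqref{eq:subg} for $y_j$, uniformly in $j$. Hence $\|y_j-\Gamma y_j\|_q\lesssim e^{-cj^2}$, and $(y_j)$ is Cauchy by Lemma \ref{lem:stab}. Its limit $y$ satisfies $y=\Gamma y$ and \eqref{eq:subg}. Uniqueness is Lemma \ref{lem:stab} with $\eta=0$.

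\emph{Pointwise estimates.} Lemmas \ref{lem:incr}, \ref{lem:cons} and \ref{lem:stab} give, in the setting of (ii),
\begin{equation}\label{eq:pointwise}
\sup_z\|y^\eps(z)-y(z)\|_q\lesssim\eps^{\frac12-}.
\end{equation}
In the setting of (iii), choose the initial frames within $C\mathsf d$ of each other at $x=0$. By Gronwall's inequality they remain so on $[-T,T]$. Then the two functions $y_0$ differ by $O(\mathsf d)$ uniformly, and the two functions $a_0^\pm$ differ by $O(\mathsf d)$ in $L^1$. So $\bar y-\Gamma\bar y=O(\mathsf d)$, and
\begin{equation}\label{eq:data}
\sup_z\|\bar y(z)-y(z)\|_q\lesssim\mathsf d^{\,1-}.
\end{equation}
For fixed smooth data, \eqref{eq:pointwise} shows that both copies of $\phi$ are the limit of $\phi^\eps$. They therefore agree, lie in $M$, and are independent of the auxiliary choices. Smooth data are dense among data of finite energy, so \eqref{eq:data} extends these properties to all data.

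\emph{H\"older norms.} Formula \eqref{eq:Gamma} gives $\|y^\pm(z)-y^\pm(z_s^\pm)\|_q\lesssim(t-s)^{1/2}$. Since $\phi$ is a component of both $y^+$ and $y^-$,
\begin{equation}\label{eq:holder}
\|\phi(z)-\phi(z')\|_q\lesssim|z-z'|^{1/2}.
\end{equation}
The field $\phi^\eps$ satisfies the same bound when $|z-z'|\le\eps$, by \eqref{eq:bounds}. For $|z-z'|>\eps$ we use \eqref{eq:pointwise}. Thus $f=\phi^\eps-\phi$ satisfies
\[
\|f(z)-f(z')\|_q\lesssim\eps^{\frac12-\beta-}|z-z'|^\beta,\qquad 0<\beta<\tfrac12 .
\]
Interpolating \eqref{eq:data} with \eqref{eq:holder} gives the same estimate for $\bar\phi-\phi$, with the factor $\mathsf d^{\,1-2\beta-}$. Kolmogorov's criterion, with $\beta$ slightly above $\alpha$ and $q$ large, completes the proof of (i)--(iii).
\end{proof}

\subsection{Error estimates in Theorem \ref{thm:scheme}}

The recursion \eqref{eq:rec} below shows that $y^h$ is admissible. By linear growth and Gronwall's inequality, its moments are bounded uniformly in $h$.

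Let $z\in C_{ij}\cap\cT$ with $i+j\ge0$. The lines $z^+$ and $z_{ij}^+$ run through the same row of cells, and $a_0^-$ depends only on $t+x$. Hence the integrands of $(\Gamma y^h)^+(z)$ and $(\Gamma y^h)^+(z_{ij})$ agree on their common range, when the line integrals are parametrized by $t+x$. The remaining ranges have length or area $O(h)$. Also $y_0\in H^1\subset C^{1/2}$. The BDG and Cauchy--Schwarz inequalities, and their mirror versions, give
\[
\|(\Gamma y^h)(z)-y^h(z)\|_q=\|(\Gamma y^h)(z)-(\Gamma y^h)(z_{ij})\|_q\lesssim h^{1/2}.
\]
If $i+j=-1$, then $t\le h/2$, and both $(y^h)^\pm(z)$ and $(\Gamma y^h)^\pm(z)$ are within $O(h^{1/2})$ of $y_0(x)$.

Lemma \ref{lem:stab} now gives $\sup_z\|y^h(z)-y(z)\|_q\lesssim h^{\frac12-}$. Passing to a nearest point of $M$ at most doubles the error. \hfill\qed

\section{Implementation of the scheme and examples}\label{sec:impl}

\subsection{The explicit recursion}

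For $i+j\ge0$, the scheme \eqref{eq:scheme} reads
\begin{equation}\label{eq:rec}
\begin{aligned}
Y^+_{i,j+1}={}&Y^+_{ij}+\frac h2F_0^+(p_{ij})+\frac12F^+(p_{ij})\Big(\int_{jh}^{(j+1)h}a_0^-(0,x)\,\d x+hJ^-_{ij}\Big)\\
&+\frac12F^+(p_{ij})\sum_{i'=-j-1}^{i-1}g_k^-(p_{i'j})\,W^k(C_{i'j})
+\sum_{i'=-j-1}^{i-1}b^+(Y_{ij},Y_{i'j})\,|C_{i'j}| ,
\end{aligned}
\end{equation}
and $Y^-_{i+1,j}$ is given by the mirror formula. The variables $W^k(C_{ij})$ are independent centered Gaussians with variance $|C_{ij}|$. By \eqref{eq:b}, $b^+(y,y')$ is a finite sum of products of a function of $y$ and a function of $y'$. Both sums in \eqref{eq:rec} can therefore be stored as running totals along characteristics. Given $y_0$ and the cell integrals of $a_0^\pm$, each node costs $O(1)$ operations, and the total cost is $O(h^{-2})$.

\subsection{Two examples}

The examples are exact calculations. We report no numerical experiments.

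\begin{example}[Sharpness]
Let $M$ be the unit circle and $\sigma_1$ its unit tangent field. Take $k_0=1$, $\gamma=0$, $\sigma_0=0$ and $(\phi_0,\phi_1)=(1,0)$. Then $\phi=e^{i\theta}$ and $\phi^\eps=e^{i\theta^\eps}$, where
\[
\theta(z)=\tfrac12W(\Delta(z)),\qquad \theta^\eps(z)=\tfrac12\int\big(\check\rho_\eps*1_{\Delta(z)}\big)\,\d W .
\]
The function $\check\rho_\eps*1_{\Delta(z)}$ has Lipschitz constant $O(\eps^{-1})$, while $1_{\Delta(z)}$ jumps along two segments. So for fixed $t>0$, the variance of $\theta^\eps-\theta$ is comparable to $\eps$. The exponent $\frac12$ in Theorem \ref{thm:main}(ii) thus cannot be increased.

If $z$ is the center of a cell and $t\ge T/2$, then the sides of $\Delta(z)$ bisect a number of cells comparable to $h^{-1}$. The conditional variance of $\theta(z)$ given all $W(C_{ij})$ is then comparable to $h$. No method based on these increments can improve the exponent in Theorem \ref{thm:scheme}. This is the argument of Walsh \cite{Wal}.
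\end{example}

\begin{example}[Isotropic noise]\label{ex:iso}
The field $\sigma_*$ is unchanged by a rotation of the basis of $\R^D$. At a given point of $M$, choose each basis vector to be tangent or normal. There $\nabla\sigma_k=0$ in the first case and $\sigma_k=0$ in the second. Hence $\sigma_*=0$.

Take $\gamma=0$, $\sigma_0=0$ and a constant map at rest as data. Since $g_k^-\otimes g_k^-=I$, the $\phi$-component of \eqref{eq:Gamma} along the light ray $z^+$ is
\[
\d\phi=E^-\d A+\frac s4\,(\operatorname{tr}S)(\phi)\,\d s
+\frac14E^-\int_0^s\big(\mathsf k(z_s^+)-\mathsf k(w_{s,r})\big)\,\d r\,\d s .
\]
Here $A$ is a martingale with bracket $\frac{s^2}4I$, and $\mathsf k$ is the limit of $\int(E^-)^\top\mathrm{Ric}(\partial_-\phi^\eps)$ along the crossing rays. The first two terms describe a time-changed Brownian motion on $M$. The third is a drift that remembers the Ricci curvature met by the incoming waves. This is why $K^\pm$ is included among the unknowns.
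\end{example}

\section{Conclusion}

For every compact target, wave maps on $\R^{1+1}$ forced by mollified space-time white noise converge globally in time, with error $O(\eps^{\frac12-})$. The mollifier enters only through the term $c_\rho\nabla_{\sigma_k}\sigma_k$, which is absent for isotropic noise. The limit depends continuously on data of finite energy and can be computed by an explicit scheme with error $O(h^{\frac12-})$. The comparison with a free wave supplies both the uniform bounds and the value of the counterterm. We have not treated data of infinite local energy or the behaviour as $t\to\infty$.

\end{document}
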